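# The higher Gaussian maps of a general curve have maximal rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k\ge2$, the $k$-th Gaussian map of a general complex curve of genus $g$ is surjective if $g\ge (k+1)(k+4)$ and injective otherwise. This answers a question of Calabri, Ciliberto and Miranda. The proof degenerates the curve to a cycle of elliptic curves.

## 1. Introduction

Let $C$ be a smooth complex projective curve of genus $g\ge2$. Let $I_k$ be the space of tensors $Q\in H^0(K_C)\otimes H^0(K_C)$ that satisfy $Q(y,x)=(-1)^kQ(x,y)$ and vanish to order at least $k$ along the diagonal $\Delta\subset C\times C$. Taking the leading term along $\Delta$ gives the $k$-th Gaussian map
$$\gamma^k:I_k\longrightarrow H^0(K_C^{\otimes(k+2)}),\qquad \ker\gamma^k=I_{k+2}.$$
Omitting the symmetry condition, as some authors do, does not change the image.

The following results were known for a general curve.

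- The Wahl map $\gamma^1$ is surjective for $g=10$ and $g\ge12$ (Ciliberto–Harris–Miranda [CHM]) and injective for $g\le8$ (Ciliberto–Miranda [CM]). It does not have maximal rank for $g=9,11$.
- The map $\gamma^2$ is injective for $g\le17$ and surjective for $g\ge18$ (Calabri–Ciliberto–Miranda [CCM]). These authors asked whether all the higher maps have maximal rank.
- Rios Ortiz [RO] proved that $\gamma^k$ is surjective for $k\ge 2$ and $g>4(k+2)^2+2$. His criterion for arbitrary K3 surfaces lowers the leading constant to $9/4$. Faro–Frediani–Lacopo [FFL] gave further curves with surjective Gaussian maps.
- In the other direction, Frediani [F] proved that $\gamma^{6g-6}$ is injective on every non-hyperelliptic curve of genus at least $4$.

We answer the question of [CCM] for all $k$ and $g$.

**Theorem.** *Let $k\ge2$ and let $C$ be a general curve of genus $g$. Then $\gamma^k$ is surjective if $g\ge(k+1)(k+4)$ and injective if $g<(k+1)(k+4)$.*

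The case $k=2$ is [CCM]; we prove the cases $k\ge3$. Thus the Wahl maps in genera $9$ and $11$ are the only failures of maximal rank in the whole hierarchy.

**Corollary A.** *For a general curve and $m\ge4$,*
$$\dim I_m=\max\Big\{0,\ \tfrac12(g-1)\big(g-(m-1)(m+2)\big)+\tfrac{1+(-1)^m}{2}\Big\}.$$
*In particular, the largest order of vanishing along $\Delta$ of a nonzero holomorphic $2$-form on $C\times C$ is $\sqrt g+O(1)$.*

**Corollary B.** *Let $k\ge3$ be odd and $g=(k+1)(k+4)$. The curves with $I_{k+2}\ne0$ form a nonempty divisor in $\mathcal M_g$.*

These divisors are higher analogues of the K3 divisor in $\mathcal M_{10}$.

**Method.** We degenerate $C$ to a cycle of $g-1$ elliptic curves. The limit of an element of $I_{k+2}$ leaves a Laurent polynomial at each node, and each component imposes a linear relation between its two polynomials. We study this relation with theta functions (§§3–4) and compose it along chains (§5). We then choose the speeds at which the nodes are smoothed so that the cyclic system has the expected number of solutions (§§6–8).

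The use of elliptic components and piecewise linear valuations is inspired by limit linear series [EH] and tropical independence [JP]. Nodal limits of theta functions are also used for interpolation in the recent proof of Nagata's conjecture; see [T]. No results from these three sources are needed.

## 2. Preliminaries

Fix $k\ge3$. Put $a=k+2$ and $\eta=(-1)^a$, and let $\chi=1$ if $a$ is even and $\chi=0$ if $a$ is odd. Write $x_+=\max(x,0)$ and set
$$p=\sum_{d\ge0}(a-1-2d)_+,\qquad p'=\sum_{d\ge0}(a-2d)_+,\qquad h_0=p+p'-2,$$
$$s=\sum_{d\ge1}(a-1-2d)_+,\qquad s'=\sum_{d\ge1}(a-4d)_+ .$$
Then $p'-p=\lceil a/2\rceil$, $\ 0<s'<s$, and $(k+1)(k+4)=2h_0+2$.

A tensor or function has *parity* $\pm$ if $Q(y,x)=\pm Q(x,y)$. Its *symmetrization* is $Q(x,y)+\eta Q(y,x)$. Consider the restriction map on tensors of parity $\eta$:
$$J:(H^0(K_C)^{\otimes2})^\eta\longrightarrow H^0\big((K_C\boxtimes K_C)|_{a\Delta}\big)^\eta .$$
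Its kernel is $\ker\gamma^k$. Its target is filtered with graded pieces $H^0(K_C^{\otimes(j+2)})$, where $0\le j\le k$ and $j\equiv k \pmod 2$. The target therefore has dimension
$$(g-1)(h_0+1+\chi),\tag{1}$$
and surjectivity of $J$ implies surjectivity of $\gamma^k$.

Put $n=g-1$. By semicontinuity it suffices to find, for each $n$, one curve for which **$J$ is surjective if $n\ge2h_0+1$ and injective if $n\le 2h_0$**. We may assume $n\ge3$. Indeed, $J$ is injective when $g\le a$, because no nonzero form vanishes to order $g$ at a general point.

A Laurent polynomial $c(X)=\sum c_AX^A$ has *range* $M$ if $c_A=0$ for $|A|>M$, and *parity* $\pm$ if $c(X^{-1})=\pm c(X)$. A polynomial of given parity is a polynomial in $X+X^{-1}$ multiplied by $1$ or $X-X^{-1}$. This gives:

**(Z)** *If the Laurent polynomials of a given range and parity form a space of dimension $d$, then a nonzero member has fewer than $d$ zeros in $(1,\infty)$, counted with multiplicity.*

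**Lemma 1.** *Let $W$ be a space of Laurent polynomials, and let $m_1,m_2,\dots$ be finitely many nonnegative integers with sum at least $\dim W$. For all but countably many $\varepsilon>0$, no nonzero member of $W$ vanishes to order $m_d$ at $e^{d\varepsilon}$ for all $d$.*

*Proof.* Choose a basis with $c_i(e^v)=v^{n_i}+\cdots$ and distinct $n_i$. Then $\varepsilon^{-n_i}c_i(e^{\varepsilon v})\to v^{n_i}$ as $\varepsilon\to0$. By Descartes' rule, a nonzero combination of these monomials has fewer than $\dim W$ positive zeros. So the assertion holds for small $\varepsilon$, and the general case follows by analyticity. ∎

The *order* of a series in $w,v$ is its lowest total degree. A bar denotes reduction modulo $q$.

**Lemma 2.** *Let $\nu$ run over $\mathbb Z+\frac12$ with $b(\nu)=(\nu^2-\frac14)/2$, or over $\mathbb Z$ with $b(\nu)=\lfloor\nu^2/4\rfloor$. Suppose that*
$$F=\sum_\nu q^{b(\nu)}e^{\nu w}F_\nu(v),\qquad F_\nu\in\mathbb C[[q,v]],$$
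*has order at least $r$, and that $F(-w,-v)=(-1)^rF(w,v)$. Then for $\nu\ne0$, the series $\bar F_\nu$ vanishes to order at least $r-2|\nu|$ at $v=0$.*

*Proof.* Fix $i<r$ and put $y_\nu=q^{b(\nu)}F_\nu^{(i)}(0)$. Then $y_{-\nu}=(-1)^{r-i}y_\nu$, and
$$\sum_\nu\nu^jy_\nu=0\qquad(0\le j<r-i,\quad j\equiv r-i \bmod 2).$$
This is an invertible Vandermonde system in the $y_\nu$ with $0\le2\nu<r-i$, where we omit $y_0=0$ if $r-i$ is odd. It expresses these unknowns, with constant coefficients, through the $y_{\nu'}$ with $2\nu'\ge r-i$. Since $b$ is strictly increasing on positive indices, $F_\nu^{(i)}(0)$ is divisible by $q$ for $0<2\nu<r-i$. ∎

## 3. The relation attached to an elliptic curve

Let $E=\mathbb C/(2\pi i\mathbb Z+\mathbb Z\log q)$, where $0<|q|<1$. Mark the points $P=\varepsilon/2$ and $P'=-\varepsilon/2$, with $\varepsilon$ non-torsion. Put
$$z=e^\varepsilon,\qquad \theta(w)=\sum_{\nu\in\mathbb Z+1/2}(-1)^{\nu-1/2}q^{(\nu^2-1/4)/2}e^{\nu w},\qquad \zeta=\theta'/\theta,$$
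$$u(x)=\zeta(x-P)-\zeta(x-P').$$
We identify a function $f$ on $E$ with the form $f\,dx$. For $\alpha\ge0$ choose a nonzero function $f_\alpha$ with divisor at least $\alpha P-(\alpha+1)P'$, taking $f_0=1$. Put $f_{-\alpha}(x)=f_\alpha(-x)$.

For an integer $h\ge0$, called the *type*, put
$$M=\lceil h/2\rceil,\qquad N=\lfloor h/2\rfloor+1.$$
Let $\mathcal Q_h$ be spanned by the symmetrizations of
$$u(x),\qquad u(x)u(y),\qquad f_\alpha(x)f_{-\beta}(y)\quad(\alpha,\beta\ge0,\ |\alpha-\beta|\le1,\ \alpha+\beta\le h).\tag{2}$$
The nonzero symmetrizations are linearly independent, because $u$ and the $f_\alpha$ are.

**Genericity.** "General $E$" means that $(q,\varepsilon)$ avoids countably many proper analytic subsets. A *fixed* vector or subspace is one chosen before $E$. Our assertions concern ranks of matrices meromorphic in $(q,\varepsilon)$. We may therefore test them over $\mathbb C((q))$, with $\varepsilon>0$ outside a countable set.

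A vector over $\mathbb C((q))$ is *primitive* if it is integral with nonzero reduction. The reduction of a subspace consists of the reductions of its integral vectors, and has the same dimension.

### Coordinates

On $E\times E$ use the local coordinates $w,v$ given by
$$w=x-y,\qquad X=e^v=\frac{\theta(x-P)\,\theta(y-P')}{\theta(x-P')\,\theta(y-P)}.$$
The map $(x,y)\mapsto(w,v)$ contracts the diagonal to the origin, and $v=w(u(y)+O(w))$ near its general point. Since $u$ is nonconstant, the order along the diagonal of a series in $w,v$, possibly with a pole along $w=0$, equals its lowest total degree. Exchanging $x$ and $y$ sends $(w,v)$ to $(-w,-v)$. The involution $\iota(x,y)=(-y,-x)$ fixes $w$ and $v$. The symbol $\partial_w$ denotes differentiation with $v$ fixed.

The Kronecker function $\phi(w,\lambda)=\theta'(0)\theta(w+\lambda)/(\theta(w)\theta(\lambda))$ satisfies the following classical identities, which are checked by comparing poles:
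$$\begin{aligned}
\phi(x,\lambda)\phi(y,-\lambda)&=\big(\partial_w+\zeta(w)-\zeta(x)+\zeta(y)-\zeta(\lambda)\big)\phi(w,\lambda),\\
\phi(w,\lambda)\phi(w,\mu)&=\big(-\partial_w+\zeta(\lambda)+\zeta(\mu)\big)\phi(w,\lambda+\mu),\\
\phi(w,\lambda)\phi(w,-\lambda)&=\zeta'(\lambda)-\zeta'(w).
\end{aligned}\tag{3}$$
For $A\ne0$ define meromorphic functions on $E\times E$ by
$$\Phi_A=X^A\phi(w,A\varepsilon),\qquad \Psi_A=-\partial_w\Phi_A,\qquad B_A=X^A\phi(x-P,A\varepsilon)\phi(y-P,-A\varepsilon).$$
Put $\Psi_0=-\zeta'(w)$, $B_0=\frac12u(x)u(y)$ and $B'_A=B_A\circ\iota$. Exchanging $x$ and $y$ sends $\Phi_A$ to $-\Phi_{-A}$ and $B_A$ to $B_{-A}$. Comparing poles and evaluating at $x=P$ gives
$$\Phi_1=\zeta(w)-\zeta(x-P')+\zeta(y-P)+\zeta(\varepsilon),\qquad \Phi_1-\Phi_{-1}=u(x)+u(y)+2\zeta(\varepsilon).\tag{4}$$
Hence, for $A\ne0$, the first identity in (3) yields
$$B_A-B'_A=(u(y)-u(x))\Phi_A,\qquad B_A+B'_A=\big(2\partial_w+\Phi_1+\Phi_{-1}-2\zeta(A\varepsilon)\big)\Phi_A.\tag{5}$$

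Let $V_r$ be the span of $1$ and the $\Phi_A$ with $0<|A|\le r$, and let $V_r^\pm$ be its parts of parity $\pm$. Each $G\in V_r$ has a *symbol* $\hat G(X)$, a Laurent polynomial of range $r$, defined by
$$\theta(w)G=\sum_A\hat G_AX^A\theta(w+A\varepsilon)=\sum_\nu(-1)^{\nu-1/2}q^{b(\nu)}e^{\nu w}\hat G(z^\nu X).\tag{6}$$
Taking symbols is an isomorphism that preserves parity. For $G=\text{const}+\sum_{A\ne0}c_A\Phi_A$, put
$$\operatorname{res}G=\sum_{A\ne0}c_AX^A=(wG)|_{w=0}.$$
If $\hat G$ is integral, then
$$\operatorname{res}G\equiv\hat G(z^{1/2}X)-\hat G(z^{-1/2}X)\pmod q.\tag{7}$$

For $c$ of range $M$, put $L(c)=\sum c_A(B_A+B'_A)$ and $\tilde c=(X-2+X^{-1})c$. Then
$$L(c)=\sum_A\tilde c_A\Psi_A+H_c,\qquad H_c\in V_{M+1},\tag{8}$$
and $\hat H_c$ is integral if $c$ is. For the terms with $A\ne0$, this follows from (3) and (5). For $A=0$, differentiate the formulas for $\Phi_{\pm1}$ using $\partial_x=\partial_w+u(x)\partial_v$. This shows that $\Psi_1-2\Psi_0+\Psi_{-1}-u(x)u(y)$ depends only on $x$. Being symmetric, it is constant.

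### The relation

Let $U=U_h$ be the space of Laurent polynomials of range $M$ and parity $\eta$ that are divisible by $(X-1)^a$. Let $U'=U'_h$ be the subspace with zero constant coefficient. For $M\ge\lfloor a/2\rfloor$,
$$\dim U'=M-\lfloor a/2\rfloor,\qquad \dim U=\dim U'+\chi.$$
Define
$$\begin{aligned}
\mathcal K_h&=\{\operatorname{res}G:\ G\in V_M^{-\eta},\ \operatorname{ord}G\ge a-1\}\subset U',\\
\mathcal S_h&=\{c\in U:\ \operatorname{ord}(L(c)+H)\ge a\text{ for some }H\in V_N^\eta\},\\
\mathcal R_h&=\{(c,c')\in U\times U:\ c'-c\in\mathcal K_h,\ c'+c\in\mathcal S_h\}.
\end{aligned}$$
These spaces increase with $h$. Put
$$\kappa=\dim V_M^{-\eta}-p=M+1-\chi-p,\qquad \sigma=p'-\dim V_N^\eta=p'-N-\chi.$$

For $Q\in\mathcal Q_h$, the expansion of $(x-P)(y-P)Q$ at $(P,P)$ has only terms of nonnegative total degree. Its degree zero part is a Laurent polynomial $c^+(Q)$ in $(x-P)/(y-P)$. Define $c^-(Q)=c^+(Q\circ\iota)$. This is the corresponding term at $(P',P')$, written in the variable $(y-P')/(x-P')$.

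**Lemma 3.** *If $Q\in\mathcal Q_h$ has order at least $a$, then $(c^-(Q),c^+(Q))\in\mathcal R_h$. If moreover $E$ is general, $\sigma\ge0$ and $c^\pm(Q)=0$, then $Q=0$.*

*Proof.* For $A\ge1$, comparison of divisors shows that
$$B_A\propto f_{A-1}(x)f_{-A}(y),\qquad B'_A\propto f_A(x)f_{1-A}(y),\qquad \Phi_{A+1}-\Phi_A\propto f_A(x)f_{-A}(y).$$
Together with (4), this gives
$$Q=\sum_{|A|\le M}(c^+_AB_A+c^-_AB'_A)+H+\lambda(u(y)-u(x)),$$
with $H\in V_N^\eta$, $\lambda\in\mathbb C$ and $c_0^+=c_0^-$. Vanishing along the diagonal passes to initial forms, so $c^\pm\in U$. Applying (5) to $Q-Q\circ\iota$ gives $c^+-c^-\in\mathcal K_h$. Also $Q+Q\circ\iota=L(c^++c^-)+2H$, so $c^++c^-\in\mathcal S_h$.

Suppose $c^\pm=0$. Then $\lambda=0$, because $u(y)-u(x)$ has order one. Thus $\theta(w)H$ has order at least $a+1$. By (6) and Lemma 2, a primitive symbol of such an $H$ would reduce to a polynomial with $p'$ zeros in $(1,\infty)$. This contradicts (Z). ∎

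## 4. The position of $\mathcal K$ and $\mathcal S$

Put $\varrho=\lfloor(a+5)/4\rfloor-\chi$. We have $\kappa-\sigma=h-h_0$ and $\kappa+\sigma=\lceil a/2\rceil+1-2\chi-(N-M)$, with $N-M\in\{0,1\}$. Therefore
$$(\kappa,\sigma)=(\varrho-1,\varrho)\ \text{ for }h=h_0-1,\qquad (\kappa,\sigma)=(\varrho,\varrho-1)\ \text{ for }h=h_0+1.\tag{9}$$
Note that $\varrho\ge2$ unless $a=6$. Also $\varrho\le s'$ unless $a=5$, where $\varrho=2$ and $s'=1$.

**Proposition 4.** *For general $E$, the following hold.*

1. *If $\kappa\ge0$, then $\dim\mathcal K=\kappa$, and $\mathcal K\cap W=0$ for any fixed $W$ of dimension at most $s$.*
2. *We have $\mathcal K\cap\mathcal S=0$ for $h\le h_0$, and $\dim(\mathcal K\cap\mathcal S)\le1$ for $h=h_0+1$.*
3. *If $0\le\sigma\le s'$, then $\operatorname{codim}_U\mathcal S\ge\sigma$, and $\mathcal S+W=U$ for any fixed $W\subset U$ of dimension at least $s'$.*
4. *If $\sigma\ge2$, then $\mathcal S$ contains no fixed nonzero vector.*
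5. *If $\kappa\ge2$, then $\mathcal K$ lies in no fixed proper subspace of $U'$.*
6. *If $h=h_0-1$, then $\mathcal K+\mathcal S$ contains no fixed subspace of dimension $s'$.*

We refer to these assertions as 4.1–4.6.

**Proof of 4.1.** By parity, $\operatorname{ord}(\theta(w)G)\ge a$ imposes at most $p$ conditions on $G\in V_M^{-\eta}$. By Lemma 2, the reduced symbol of an integral solution is divisible by
$$\Pi(X)=\prod_{\nu=1/2,\,3/2,\dots}(X+X^{-1}-z^\nu-z^{-\nu})^{(a-2\nu)_+}.$$
This polynomial has top exponent $p$. Its multiples of range $M$ and parity $-\eta$ form a space of dimension $\kappa$, so they are exactly the reduced symbols of solutions. By (7),
$$\bar{\mathcal K}=\{f(z^{1/2}X)-f(z^{-1/2}X):\ \Pi\mid f,\ f\text{ of range }M\text{ and parity }-\eta\},\tag{10}$$
and this space has dimension $\kappa$. Its members vanish at $z^d$ to order at least $(a-1-2d)_+$ for each $d\ge1$. Now apply Lemma 1. ∎

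**Proof of 4.2.** Let $c=\operatorname{res}G\in\mathcal K\cap\mathcal S$, and write $\theta=\theta(w)$. Since $M\le N$, formula (5) gives $H\in V_N^\eta$ such that
$$2\partial_w(\theta G)+(\Phi_1+\Phi_{-1}-2\zeta(w))\,\theta G+\theta H$$
has order at least $a+1$. Since $\Phi_{\pm1}=e^{\pm v}(w^{-1}\pm\zeta(\varepsilon)+O(w))$, the factor $\Phi_1+\Phi_{-1}-2\zeta(w)$ has positive order. Hence
$$\operatorname{ord}(\theta G)\ge a,\qquad \operatorname{ord}\big(2\partial_w(\theta G)+\theta H\big)\ge a+1.\tag{11}$$
Raising $h$ by one adds one dimension to the space of pairs $(G,H)$. So it suffices to show that (11) has no nonzero solution for $h=h_0$.

Take a primitive solution. By Lemma 2, the reduced symbols of $G$ and $H$ are $\Pi G_1$ and $\Pi H_1$, where
$$2\nu G_1(z^\nu)+H_1(z^\nu)=0\qquad(\nu\in\mathbb Z+\tfrac12,\ |\nu|\le a/2).$$
Thus $(2v/\varepsilon)G_1(e^v)+H_1(e^v)$ has $2\lceil a/2\rceil$ real zeros. By (9) we have $N\ge M\ge p$, so it is a combination of
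$$(2(M-p)+1)+(2(N-p)+1)=2(p'-p)=2\lceil a/2\rceil$$
functions $ve^{jv}$ and $e^{jv}$. By Rolle's theorem, a nonzero sum $\sum P_j(v)e^{jv}$ has fewer than $\sum(\deg P_j+1)$ real zeros. Hence $G_1=H_1=0$, a contradiction. ∎

**Proof of 4.3.** For $c\in U$, the polar part of $\theta(w)(L(c)+H)$ is a multiple of $\tilde c(e^v)/w$, which has order at least $a+1$. The condition $\operatorname{ord}(L(c)+H)\ge a$ is therefore the vanishing of the $p'$ Taylor coefficients of $\theta(w)(L(c)+H)$ in degrees $a-1,a-3,\dots$.

We may assume $\dim W=s'$. Choose $N_0\le N$ with $\dim V^\eta_{N_0}=p'-s'$. We show that these coefficients define an injection $W\oplus V_{N_0}^\eta\to\mathbb C^{p'}$. It is then a bijection. Hence $\mathcal S+W=U$, and $U/\mathcal S$ is the cokernel of $V_N^\eta\to\mathbb C^{p'}$, which gives both assertions.

Let $(c,\hat H)$ be a primitive solution and put $F=\theta(w)^2(L(c)+H)$. By (8), the coefficient of $X^A$ in $F$ is holomorphic in $w$ and has the quasi-periodicity of $\theta(w)\theta(w+A\varepsilon)$. Hence
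$$F=\sum_{\nu\in\mathbb Z}q^{\lfloor\nu^2/4\rfloor}e^{\nu w}T_\nu(z^{\nu/2}X),$$
where the $T_\nu$ are integral Laurent polynomials of parity $\eta$ that depend only on $\nu$ modulo $2$. Lemma 2 and restriction to $w=0$ give
$$\operatorname{ord}_{z^{\nu/2}}\bar T_\nu\ge a+2-2\nu\quad(\nu\ge1),\qquad \bar{\tilde c}(X)=\bar T_0(X)+\bar T_1(z^{1/2}X)+\bar T_1(z^{-1/2}X).\tag{12}$$
So $\bar c\in W$ vanishes at $z^d$ to order $(a-4d)_+$ for all $d\ge1$. Lemma 1 gives $\bar c=0$.

By (6), $\bar T_1$ is now the reduction of $\hat H$. By (12) it vanishes to order $a$ at $z^{1/2}$, and to order $(a+2-4d)_+$ at $z^{d+1/2}$ for $d\ge1$. These are $p'-s'$ zeros, so (Z) gives $\bar T_1=0$. This contradicts primitivity. ∎

**Proof of 4.4.** We prove the stronger statement that every member of $\bar{\mathcal S}$ vanishes at $z$. Suppose that $c\in\mathcal S$ is integral and $\bar c(z)\ne0$. By (8), some function $\sum\tilde c_A\Psi_A+H$ has order at least $a$, where the coefficients of the negative powers of $q$ in $\hat H$ have range $N$ and parity $\eta$.

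Differentiating the Fourier expansion of the Kronecker function [Za, §3] gives, for all $A$,
$$\Psi_A=X^A\Big(\frac1{4\sinh^2(w/2)}+\sum_{d,m\ge1}d\,q^{dm}\big(e^{dw}z^{mA}+e^{-dw}z^{-mA}\big)\Big).$$
For $i\le a$ and $r\ge0$, let $y_{i,r}$ be the coefficient of $e^{(r+1/2)w}$ in
$$\partial_v^i\Big[\theta(w)\Big(\sum\tilde c_A\Psi_A+H\Big)\Big]_{v=0}.$$
The $\sinh$ term does not contribute, since $(X-1)^{a+2}$ divides $\tilde c$. With $\partial_v=X\,d/dX$, we obtain
$$y_{i,r}=(-1)^rq^{r(r+1)/2}(\partial_v^i\hat H)(z^{r+1/2})+O(q^r).\tag{13}$$
For $r\ge1$ the error term is $q^r(\partial_v^i\tilde c)(z)+O(q^{r+1})$. Indeed, the term $\nu=j+\frac12$ of $\theta$ contributes with $q$-order at least $j(j+1)/2+|r-j|\ge r$. Only $j=0,1$ can reach order $r$, and their coefficients are $r$ and $-(r-1)$.

Let $-\beta$ be the $q$-order of $\hat H$. The Vandermonde argument of Lemma 2 shows that
$$\operatorname{ord}_q y_{i,r}\ge\min\{r+1,\ (r+1)(r+2)/2-\beta\}\qquad(i<a-2r).\tag{14}$$
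Put $r_0=\lfloor(a-1)/2\rfloor\ge2$. If $\beta<r_0(r_0-1)/2$, then (13) gives $\operatorname{ord}_qy_{0,r_0}=r_0$, contradicting (14). So $\beta\ge r_0(r_0-1)/2>0$.

For $r<r_0$, formulas (13) and (14) now show that the reduction of $q^\beta\hat H$ vanishes to order $a-2r$ at $z^{r+1/2}$. It has range $N$, parity $\eta$, and at least $p'-2\ge p'-\sigma$ zeros in $(1,\infty)$. This contradicts (Z). ∎

**Proof of 4.5.** Let $\xi$ be a linear form on $U'$ that vanishes on $\mathcal K$ for general $E$. It then vanishes on (10), identically in $z$. The polynomial $f=\Pi\cdot(X^j-\eta X^{-j})$, for $\chi\le j\le M-p$, gives a member of (10) with top exponent $p+j$. By induction on $M$ it therefore suffices to treat $M=p+\chi+1$.

Extend $\xi$ to all Laurent polynomials of range $M$ so that it vanishes on those of parity $-\eta$. The hypothesis becomes $\xi(f(z^{1/2}X))=0$. Up to a scalar, $\Pi(z^{1/2}X)$ equals $(X-1)^{a-1}\sum\pi_rX^r$, where
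$$\sum_{r=-p}^{s}\pi_rX^r=\prod_{d\ge1}(1-z^{-d}X)^{(a-1-2d)_+}(1-z^{-d}X^{-1})^{(a+1-2d)_+}.$$
Let $-D(r)$ be the degree of $\pi_r$ in $z$, with $D=\infty$ outside $[-p,s]$. Then $D(0)=0$. Moving away from $0$, the increments of $D$ are the integers $d\ge1$ in increasing order. Each is repeated $(a-1-2d)_+$ times on the right and $(a+1-2d)_+$ times on the left.

Put $\xi_r=\xi((X-1)^{a-1}X^r)$ for $-p-\chi-1\le r\le s+\chi+1$. We have
$$\sum_r\xi_r\,(z^j\pi_{r-j}-\eta\pi_{r+j})=0\qquad(j=\chi,\ \chi+1).\tag{15}$$
We may assume $\xi_0=0$. If $\chi=0$, this follows from (15) with $j=0$. If $\chi=1$, add to $\xi$ a multiple of the constant-coefficient functional, which vanishes on $U'$.

Suppose that some $\xi_r\ne0$. If this happens only at the two extreme indices, then (15) with $j=\chi+1$ is impossible, since its two possible terms have the different degrees $\chi+1-D(s)$ and $-D(-p)$.

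Otherwise consider $j=\chi$. The coefficient of $\xi_r$ has degree $\chi-D(r-\chi)$ for $r>0$, and degree $-D(r+\chi)$ for $r<0$. The leading terms must cancel. So there are indices with $\xi_r\neq0$ on both sides of $0$, and the nearest ones $r_-<0<r_+$ satisfy
$$D(r_+-\chi)=D(r_-+\chi)+\chi<\infty.\tag{16}$$
In particular $r_+-\chi\ge1$. Let $d_+$ and $d_-$ be the last increments of $D$ on the way from $0$ to $r_+-\chi$ and to $r_-+\chi$, respectively. Put $d_-=0$ if $r_-+\chi=0$. Each increment occurs at least as often on the left as on the right, so (16) implies $d_-\le d_+$.

Now pass to $j=\chi+1$. The largest degree among terms with $r>0$ increases by $1+d_+$ and is attained only at $r_+$. The largest degree among terms with $r<0$ increases by at most $d_-$. So (15) has a unique leading term, which is impossible. Hence all $\xi_r$ vanish, and $\xi=0$ on $U'$. ∎

**Proof of 4.6.** Let $a\ge6$. By (9), 4.1 and 4.3, we have $\mathcal K+\mathcal S\ne U$, while $\mathcal S+W=U$ for fixed $W$ of dimension $s'$. This proves the assertion.

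Let $a=5$, so that $M=6$, $N=7$ and $s'=1$. By (10), $\bar{\mathcal K}$ is a line whose generator vanishes to order exactly $2$ at $z$. All members of $\bar{\mathcal S}$ vanish at $z$, by the proof of 4.4. It suffices to show that $\bar{\mathcal K}\cap\bar{\mathcal S}=0$, since the whole reduction of $\mathcal K+\mathcal S$ then vanishes at $z$.

If the intersection were nonzero, there would be a primitive pair $(c,\hat H)$ with $\operatorname{ord}(L(c)+H)\ge5$ and $\bar c\in\bar{\mathcal K}$, where rescaling may have made $\bar c$ zero. By (12), $\bar T_1$ vanishes to order $5$ at $z^{1/2}$ and to order $2$ at $z^{3/2}$. It has range $7$ and parity $-$, so it is zero by (Z). Then (12) shows that $\bar c$ vanishes to order $3$ at $z$, so $\bar c=0$. The reduction of $\hat H$ is now $\bar T_1=0$, contradicting primitivity. ∎

## 5. Chains

Choose two-pointed elliptic curves $E_1,\dots,E_r$ successively, each general with respect to the earlier choices. A *chain of type $h$ and length $r$* is a sequence $c^{(0)},\dots,c^{(r)}$ with $(c^{(l-1)},c^{(l)})\in\mathcal R_h(E_l)$. By 4.2, a chain of type at most $h_0$ is determined by any one of its terms. Write $\mathcal R(W)$ for the set of $c'$ such that $(c,c')\in\mathcal R$ for some $c\in W$.

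**Lemma 5.** *Let $a\ne6$ and $h=h_0-1$. The chains of length $r$ form a space of dimension at most $(\dim U-r)_+$. Those starting in a fixed subspace $W$ form a space of dimension at most $(\dim W+1-r)_+$.*

*Proof.* The relation $\mathcal R$ is the graph of an injective map defined on $\mathcal K+\mathcal S$. Let $Y$ be the space of fixed vectors that lie in $\mathcal K+\mathcal S$ for general $E$. By 4.6, $\dim Y<s'$; in particular $Y\ne U$. Define
$$\pi(W)=\begin{cases}\dim W+1&\text{if }0\ne W\subset Y,\\ \dim W&\text{otherwise.}\end{cases}$$
It suffices to prove $\pi(\mathcal R(W))<\pi(W)$ for fixed $W\ne0$ and general $E$. This follows from the definition of $Y$ unless $0\ne\mathcal R(W)\subset Y$, which we now assume.

Suppose $W\subset Y$. If $c\in W$ has image $c'$, then $c'-c\in\mathcal K\cap Y=0$ by 4.1, so $c\in\mathcal S$. By 4.4, $\dim\mathcal R(W)<\dim W$, as required.

Suppose $W\not\subset Y$. Then $\dim W\ge2$. Fix a plane $W'\subset W$ not contained in $Y$. Since $\dim(Y+W')\le s'+1\le s$, we have $\mathcal K\cap(Y+W')=0$. Any $c\in W'$ in the domain of $\mathcal R$ therefore equals its image, and so lies in $W'\cap Y\cap\mathcal S$. This space is zero by 4.4, because $\dim(W'\cap Y)\le1$. Hence $\dim\mathcal R(W)\le\dim W-2$, as required. ∎

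**Lemma 6.** *Let $a\ne6$ and $h=h_0+1$. A chain of length $r\le\dim U'$ whose first and last terms vanish is zero.*

*Proof.* By 4.2 we may assume that $\mathcal K\cap\mathcal S$ is a line. Let $Y\subset U'$ be the smallest fixed subspace containing this line for general $E$. By 4.1, $\dim Y>s$.

Put $W_0=0$ and $W_l=\mathcal R(E_l)(W_{l-1})\subset U'$. Each step raises the dimension by at most one. We show by induction that $Y\not\subset W_l$ for $l<\dim U'$.

Enlarge $W_{l-1}$ to a subspace $W$ of codimension two in $U'$ that does not contain $Y$. Then $Y+W$ has codimension at most one, and $\dim(Y\cap W)\ge s-1\ge s'$. By 4.5 and 4.3,
$$\mathcal K+Y+W=U',\qquad \mathcal S+(Y\cap W)=U.$$
Given $c\in W$ and $c'\in\mathcal K$, choose $y\in Y\cap W$ with $2c+c'+2y\in\mathcal S$. Then $(c+y,\,c+c'+y)\in\mathcal R$. If $Y\subset\mathcal R(W)$, it follows that $\mathcal R(W)\supset W+\mathcal K+Y=U'$. This is impossible, since $\dim\mathcal R(W)\le\dim W+1$. The induction is complete.

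Thus, for $l\le r$, the line $(\mathcal K\cap\mathcal S)(E_l)$ is not contained in $W_{l-1}$. If $c^{(l)}=0$, then $c^{(l-1)}$ lies in both, so it is zero. Descending induction proves the lemma. ∎

## 6. Degeneration to a cycle of elliptic curves

Consider a cycle with vertices $l\in\mathbb Z/n$. Label its edges by their midpoints $b=l+\frac12$, and give them positive rational weights $\ell_b$.

An *arc* is an interval $[i,j]$ with integer ends, modulo translation by $n$. It has length $\delta=j-i$, centre $\mu=(i+j)/2$, and
$$\operatorname{cost}[i,j]=\sum_{i<b<j}\ell_b\Big(\frac{\delta+1}2-|b-\mu|\Big).$$
An arc with $0\le\delta<n$ is *cheap* if it costs strictly less than its complement $[j,i+n]$.

Let $\mathcal A$ be a set of cheap arcs containing all arcs of length zero. The *type* $h_l$ of the vertex $l$ is the largest length of an arc of $\mathcal A$ with $|\mu-l|\le\frac12$. Given curves $(E_l,P_l,P'_l)$, let $Z_{\mathcal A}$ be the space of cyclic sequences $(c^{(b)})$ such that
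$$(c^{(l-1/2)},c^{(l+1/2)})\in\mathcal R_{h_l}(E_l)\quad\text{for all }l.$$

**Proposition 7.** *Suppose that each $E_l$ is general and that $\sigma\ge0$ for each type $h_l$. There is a smooth curve of genus $n+1$ over $\mathbb C((t))$, with a basis $\omega_*,\omega_1,\dots,\omega_n$ of holomorphic forms, having the following property. If $T_{\mathcal A}$ is spanned by the symmetrizations of*
$$\omega_*\otimes\omega_*,\qquad \omega_*\otimes\omega_i,\qquad \omega_i\otimes\omega_j\quad([i,j]\in\mathcal A),$$
*then $\dim(T_{\mathcal A}\cap\ker J)\le\dim Z_{\mathcal A}$.*

*Proof.* Multiply the weights by a sufficiently divisible integer. Glue $P_l$ to $P'_{l+1}$, and smooth the resulting stable curve over $\mathbb C[[t]]$ with local equation $\rho\rho'=t^{\ell_b}$ at the node $b$. The special fibre of the minimal regular model is a reduced cycle. Its components $C_x$ correspond to the integer points $x$ of a circle on which the edge $b$ has length $\ell_b$. Let $\omega$ be the relative dualizing sheaf. Choose a section $\omega_*$ that restricts to $u\,dx$ on every $E_l$.

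*The forms $\omega_i$.* On the universal cover of the circle, let $\tilde\varphi_i$ be the piecewise linear function that vanishes at the vertex $i$, has slopes $1,2,3,\dots$ on the successive edges to its right, and has slopes $-1,-2,-3,\dots$ on those to its left. Put $\varphi_i=\min_{r\in\mathbb Z}\tilde\varphi_{i+rn}$. This is a function on the circle. There is exactly one point where two lifts attain the minimum. By our scaling it is an integer point; let $\Gamma$ be the corresponding component.

Put $\mathcal L=\omega(-\sum_x\varphi_i(x)C_x)$. The components other than $\Gamma$ form a chain. Along this chain, $\mathcal L$ is trivial on $E_i$ and on the rational components. For $\alpha\ge1$ it restricts to $\mathcal O((\alpha+1)P'-\alpha P)$ on $E_{i+\alpha}$, and symmetrically on $E_{i-\alpha}$. Each of these restrictions has one section up to scale. That section does not vanish at the nodes, since $P-P'$ is non-torsion.

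A section on the special fibre that vanishes on $E_i$ therefore vanishes on the whole chain. The degree of $\mathcal L|_\Gamma$ is $n+1$ if $\Gamma$ is rational and $n+2$ if it is elliptic. In both cases, such sections form a space of dimension $n$. The global sections of $\mathcal L$ restrict to a space of dimension $n+1$, so some global section $\omega_i$ is nonzero on $E_i$.

This form has order at least $\varphi_i(l)$ along every $E_l$. Along the chain, equality holds and its leading term on $E_l$ is a nonzero multiple of $f_{l-i}$. As a section of $\omega$, it is nonzero on $E_i$ and zero on the other $E_l$. Hence $\omega_*,\omega_1,\dots,\omega_n$ is a basis.

*Products.* For $i\le j$, the minimum of $\tilde\varphi_i+\tilde\varphi_j$ is $\operatorname{cost}[i,j]$. The vertices attaining it are exactly those with $|l-\mu|\le\frac12$. Cost increases strictly under inclusion of intervals. So, if $[i,j]$ is cheap, the same statements hold for $\varphi_i+\varphi_j$, and the minimizing lifts are unique at these vertices.

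Consequently $t^{-\operatorname{cost}[i,j]}\omega_i\otimes\omega_j$ restricts on $E_l\times E_l$ to a nonzero multiple of $f_{l-i}(x)f_{l-j}(y)$ if $|l-\mu|\le\frac12$, and to zero otherwise. The symmetrizations of these normalized products, and of the products involving $\omega_*$, span a lattice $\Lambda\subset T_{\mathcal A}$. By the independence in (2), restriction defines an injection
$$\Lambda/t\Lambda\hookrightarrow\bigoplus_l\mathcal Q_{h_l}(E_l),\qquad Q\mapsto(Q_l).$$

*Matching at the nodes.* We claim that $c^+(Q_l)=c^-(Q_{l+1})$. The only generators that contribute are $\omega_*\otimes\omega_*$, for which the claim is clear, and those of arcs $[i,j]$ of length $2A-1$ centred at $l+\frac12$. Let $\rho$ be the coordinate at this node that restricts to a coordinate on $E_l$. Up to units near the node,
$$\omega_i=t^{\varphi_i(l)}\rho^A\frac{d\rho}\rho,\qquad \omega_j=t^{\varphi_j(l)}\rho^{-A}\frac{d\rho}\rho .$$
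The claim follows from $\rho(x)/\rho(y)=\rho'(y)/\rho'(x)$ and $d\rho/\rho=-d\rho'/\rho'$.

Finally, the reduction of $T_{\mathcal A}\cap\ker J$ has the same dimension as that space, and all its restrictions $Q_l$ have order at least $a$. By Lemma 3 it injects into $Z_{\mathcal A}$. ∎

We mostly use weights equal to $1$, except for one *heavy edge* $b_0$ of weight $1+\lambda$. An arc then costs
$$\lfloor(\delta+1)^2/4\rfloor+\lambda\tau,\tag{17}$$
where $\tau=\frac{\delta+1}2-|b_0-\mu|$ if the arc contains $b_0$, and $\tau=0$ otherwise.

**Lemma 8.**

1. *For small $\lambda>0$, the cheap arcs are those of length less than $n/2$, and those of length $n/2$ that avoid the heavy edge.*
2. *Let $n=2h+1$, $h\ge4$ and $1\le m\le h/2$. For suitable weights, the cheap arcs are obtained from the arcs of length at most $h$ by replacing $m$ consecutive arcs of length $h$ with their complements.*

*Proof.* The first assertion follows from (17). For the second, let $\lambda$ increase from $0$ to $3$. Arcs of length at most $h-1$ stay cheap, since
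$$\lfloor(h+3)^2/4\rfloor-\lfloor h^2/4\rfloor>3h/2\ge\lambda\tau.$$
An arc of length $h$ is replaced by its complement once $\lambda\tau>\lfloor h/2\rfloor+1$. The replacements occur in order of distance from $b_0$, at most two at a time. At least $(2h-2)/3\ge h/2$ have occurred when $\lambda=3$. Slightly increasing the weight of a neighbour of $b_0$ separates simultaneous replacements, so we can stop after exactly $m$. ∎

## 7. Proof of the theorem for $k\ne4$

In this section $a\ne6$. All types will be at most $h_0+1$, so Proposition 7 applies by (9).

**Injectivity for $n\le2h_0$.** Use the weights of Lemma 8(1), and let $\mathcal A$ consist of all cheap arcs. Then $T_{\mathcal A}$ is the whole source of $J$, so we must show that $Z_{\mathcal A}=0$.

If $n<2h_0$, all types are at most $h_0-1$. Each $c^{(b)}$ lies in $U_{\lfloor n/2\rfloor}$, which has dimension less than $n$. Lemma 5, applied once around the cycle, gives $Z_{\mathcal A}=0$.

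If $n=2h_0$, all types are at most $h_0$, and at least $h_0-1$ consecutive vertices have type at most $h_0-1$. Since $h_0-1\ge\dim U_{h_0-1}$, Lemma 5 shows that the $c^{(b)}$ vanish along this run. By 4.2 they vanish everywhere.

**Surjectivity for $n\ge2h_0+1$.** Put $m=\dim U'_{h_0}\le h_0/2$. Start with all arcs of length at most $h_0$. Remove $m$ consecutive arcs of length $h_0$, and add $m$ consecutive arcs of length $h_0+1$ on the opposite side of the cycle. Call the resulting set $\mathcal A$. All its arcs are cheap for suitable weights, by Lemma 8(2) if $n=2h_0+1$ and by Lemma 8(1) otherwise. We have
$$\dim T_{\mathcal A}=nh_0+n+\chi(n+1).$$
This exceeds the dimension (1) of the target by $\chi$. It therefore suffices to prove $\dim Z_{\mathcal A}\le\chi$.

If $h_0$ is even, there is a run of $m$ vertices of type $h_0-1$ and a disjoint run of $m+1$ vertices of type $h_0+1$. If $h_0$ is odd, these runs have $m-1$ and $m$ vertices. In both cases their lengths are
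$$\dim U_{h_0-1}-\chi\qquad\text{and}\qquad\dim U'_{h_0+1}.$$
All other vertices have type at most $h_0$.

By Lemma 5, the restrictions of elements of $Z_{\mathcal A}$ to the first run form a space of dimension at most $\chi$. If an element vanishes there, then by 4.2 it vanishes all the way to both ends of the second run. By Lemma 6 it is zero. Hence $\dim Z_{\mathcal A}\le\chi$. ∎

## 8. The case $k=4$

Here $a=6$, $\chi=1$, $h_0=19$, $s=4$ and $s'=2$. Since $\varrho=1$, we also need the types $17$ and $21$.

| $h$ | 17 | 18 | 19 | 20 | 21 |
|---|---|---|---|---|---|
| $\kappa$ | 0 | 0 | 1 | 1 | 2 |
| $\sigma$ | 2 | 1 | 1 | 0 | 0 |

Also $U_{17}=U_{18}$ has dimension $7$, and $\dim U'_{21}=8$. The following two observations replace Lemmas 5 and 6.

**(I)** Along a run of types at most $18$ we have $\mathcal K=0$. So $c^{(b)}$ is constant and lies in the intersection of the spaces $\mathcal S$. By 4.3, a general $\mathcal S_{18}$ lowers the dimension of any fixed subspace of dimension at least $2$. By 4.3 and 4.4, a general $\mathcal S_{17}$ has codimension at least $2$ and lowers the dimension of any fixed nonzero subspace.

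**(II)** *For six general curves, the sum of two spaces $\mathcal K_{21}$ and four spaces $\mathcal K_{20}$ is direct.* Hence a run with these types admits no nonzero sequence vanishing at both ends.

To prove (II), expand the generator of $\bar{\mathcal K}_{20}$ given by $f=(X-X^{-1})\Pi$ in (10) as a power series in $v$ and $\varepsilon$. Its lowest homogeneous part, evaluated at $\varepsilon=1$, is
$$\begin{aligned}
&2v^6(v^2-1)^3(v^2-4)(19v^4+133v^2+64)\\
&\qquad=2\,(19v^{18}-582v^{14}+1300v^{12}-693v^{10}-300v^8+256v^6).
\end{aligned}$$
Thus six of its Taylor coefficients in $v$ vanish to different orders in $\varepsilon$. So the smallest fixed subspace $Y$ containing a general $\mathcal K_{20}$ has dimension at least $6$.

By 4.1 and 4.5, two general spaces $\mathcal K_{21}$ are independent and together surject onto $U'_{21}/Y$. No proper subspace of $U'_{21}$ containing both of them can contain $Y$. We can therefore add four independent lines $\mathcal K_{20}$ one at a time. This proves (II).

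**Injectivity for $n\le38$.** Let $\mathcal A$ consist of all cheap arcs. If $n\le35$, use small $\lambda$. All types are at most $17$ and $\dim U_{\lfloor n/2\rfloor}<n$, so (I) gives $Z_{\mathcal A}=0$.

If $n=36,37,38$, take $\lambda=7/3$. Formula (17) shows the following.

- No arc costs the same as its complement.
- The two arcs of length $18$ centred at the ends of the heavy edge are not cheap.
- No cheap arc of length at least $19$ contains the heavy edge.
- The only cheap arcs of length greater than $19$ are two consecutive arcs of length $20$, when $n=38$.

So seven consecutive vertices around the heavy edge have type at most $18$, and one of them has type at most $17$. Applying (I) to that vertex last shows that the $c^{(b)}$ vanish along this run. They then vanish everywhere by 4.2 and the independence of two general lines $\mathcal K_{20}$.

**Surjectivity for $n\ge39$.** Start with all arcs of length at most $19$. Remove six consecutive arcs of length $19$, and the arc of length $18$ centred at the middle of this group. On the opposite side, add six consecutive arcs of length $20$, and the arc of length $21$ centred at their middle. As in §7, it suffices to show that this set $\mathcal A$ consists of cheap arcs for some weights, and that $\dim Z_{\mathcal A}\le1$.

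There are two runs, with types
$$(18,18,17,18,18)\qquad\text{and}\qquad(20,20,21,21,20,20).$$
All other types are at most $19$. Applying (I) to the vertex of type $17$ first, we find that the first run leaves a space of dimension at most $7-2-4=1$. An element that vanishes there is zero by 4.2 and (II). Thus $\dim Z_{\mathcal A}\le1$.

It remains to choose the weights. For $n\ge42$ use Lemma 8(1). For $n=41$ use Lemma 8(2) with $m=1$. For $n=40$ take $\lambda=11/5$. By (17), the only change from Lemma 8(1) is then that the arc of length $19$ centred on the heavy edge is replaced by its complement of length $21$. We include the former among the six removed arcs.

For $n=39$, give weight $10$ to the four edges $\pm\frac12,\pm\frac{31}2$, and weight $1$ to the others. Consider an arc of length $\delta\le19$ and centre $\mu$, with $|\mu|\le39/2$. Its cost minus that of its complement is
$$\lfloor(\delta+1)^2/4\rfloor-\lfloor(40-\delta)^2/4\rfloor+9\,(2\delta-d+r-2),$$
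where $d$ is the sum of the cyclic distances from $\mu$ to the four edges, and $r$ is the number of them that the arc contains.

The first difference is $-10$ for $\delta=19$, is $-31$ for $\delta=18$, and is at most $-51$ for $\delta\le17$. If $|\mu|\ge4$, then $d\ge39$ and $r\le3$. If $|\mu|<4$, then $d=31+\max(1,2|\mu|)$ and $r\le2$, with $r=2$ for $\delta\ge18$. So the expression is positive exactly when $\delta=19$ and $|\mu|\le\frac52$, or $\delta=18$ and $\mu=0$. It is negative otherwise. The cheap arcs are therefore exactly the required set $\mathcal A$.

This completes the proof of the theorem. ∎

## 9. Proofs of the corollaries

We have shown that $J$ has maximal rank on a general curve for every $a\ge5$. Subtracting (1) from the dimension of its source gives Corollary A for $m\ge5$. The case $m=4$ follows from Noether's theorem and [CCM].

In the situation of Corollary B, $J$ is a generically invertible map between vector bundles of equal rank on $\mathcal M_g$. Its determinant vanishes exactly where $I_{k+2}\ne0$. By Mumford's formula $c_1(\pi_*\omega^{\otimes r})=(6r^2-6r+1)\lambda_1$ [M], where $\lambda_1$ is the Hodge class, the determinant has class
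$$\Big(\sum_{j=1,3,\dots,k}\big(6(j+1)(j+2)+1\big)-(g-1)\Big)\lambda_1 .$$
The coefficient is positive, and $\lambda_1$ is not torsion for $g\ge3$. The divisor is therefore nonempty. ∎
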